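\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={\arabic*.}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Quantum unique ergodicity on $GL(3)$]{Quantum unique ergodicity on $GL(3)$:\\A rate in every weight.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantum unique ergodicity, with a rate of convergence, for Hecke cusp forms on $SL(3,\Z)\backslash SL(3,\R)$.
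The mass of a form of minimal $K$-type with spectral parameters $\mu$ equidistributes with error $O((\log\log\|\mu\|)^{-c})$.
The estimate is unconditional, holds for every form, and is uniform in the weight and in the position of $\mu$.
It therefore covers spherical forms on or near the walls, possible non-tempered forms, and forms of large weight, among them the cohomological forms.
The proof uses no classification of invariant measures.
Its main tool is expansion in the finite groups $SL(3,\Z/q\Z)$, applied to the Hecke neighbors of a long diagonal orbit.
\end{abstract}

\maketitle

\section{Introduction}

Buttcane \cite{But} sorted the cusp forms for $SL(3,\Z)$ by their minimal weight $d$ and wrote out the resulting spectral expansion.
Besides the forms of weight zero and one, there is a family for each $d\ge2$.
These families take the place of the holomorphic modular forms, and they contain the cohomological forms.
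With the list in hand, a basic question about an individual form is where its mass lies.
The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS}, carried over to higher rank by Silberman and Venkatesh \cite{SV1}, suggests that the mass spreads out evenly as the parameters grow.

On the modular surface there are two approaches.
Lindenstrauss \cite{Lin} treated Maass forms by classifying invariant measures, with the entropy bound of Bourgain and Lindenstrauss \cite{BL} as input, and Soundararajan \cite{So} showed that no mass escapes.
This gives no rate.
Holowinsky and Soundararajan \cite{HS} treated holomorphic forms through triple product $L$-functions and shifted convolution sums, and they saved a power of the logarithm.
Huang \cite{Hu}, Thorner \cite{Th} and Zenz \cite{Ze} have recently extended that saving to Maass forms.

The second approach is not available on $GL(3)$, where no formula is known for the triple product of cusp forms in terms of $L$-functions.
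The first was used by Silberman and Venkatesh \cite{SV1,SV2}, together with \cite{EKL}, for spherical forms on compact quotients attached to division algebras of prime degree.
They require the spectral parameters to stay away from the walls; see \cite{Sil} for the microlocal lift near a wall.
This is the closest earlier work, and it again gives no rate.
We know of no previous quantitative QUE theorem for cusp forms of large spectral parameter on a simple group of higher rank.

We prove one here for $SL(3,\Z)$, in the spectral and weight aspects at once.
It is theorem \ref{thm:QUE}, and its form for the minimal $K$-types is corollary \ref{cor:Min}.
We deduce it from theorem \ref{thm:Orbit}, which says that a point chosen at random from the mass of a Hecke cusp form has a nearly equidistributed orbit under one singular diagonal flow.
The proof of that theorem rests on three observations:
\begin{enumerate}
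\item The pieces of an orbit are recorded by elements of $SL(3,\Z)$.
At most time scales, consecutive pieces are nearly independent, so their product behaves like a random walk.

\item The Hecke neighbors of the orbit at a prime $p$ are steered by this walk modulo a power of $p$.
The walk has a spectral gap when $\log p$ is comparable to the length of a piece.
As a result, \emph{every} neighbor of a typical orbit is nearly equidistributed.

\item A Hecke eigenfunction cannot give much mass to a set whose points have no neighbors in common.
Hence a typical orbit is itself a neighbor, or a neighbor of a neighbor, of a typical orbit.
\end{enumerate}

Several ingredients have well-known sources.
The bound for tubes in section \ref{sect:Tube} uses the amplification method of \cite{BL,SV2}.
The bound in the cusp in section \ref{sect:Cusp} is a crude relative of \cite{So}, and the spectral gap comes from the method of Bourgain and Gamburd \cite{BG}.
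The choice of a good scale from a telescoping sum of entropies is like that in Tao's entropy decrement argument \cite{Tao2}.
On the circle, the principle that positive entropy forces equidistribution under commuting arithmetic maps appears in the work of Host \cite{Host} and, with a rate, in \cite{BLMV}.
The substantial results that we quote are stated in theorem \ref{thm:ext}.

The rate we obtain is weaker than the one known in rank one, and one expects the truth to be a power of $\|\mu\|$.
We also do not treat vectors whose weight is much larger than their spectral parameters.

\section{Some notation}

Let $G=SL(3,\R)$, $\Gamma=SL(3,\Z)$, $K=SO(3,\R)$ and $X=\Gamma\backslash G$, with invariant probability measure $m$.
We identify $G$ with $GL(3,\R)/\R^\times$, so that any invertible matrix defines an element of $G$.
Vectors are rows, $1$ is the identity matrix, $E_{ij}$ are the matrix units, and $\|\cdot\|$ is the operator norm.
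The Lie algebra $\mathfrak g$ acts on functions by right differentiation.
As in \cite{But}, the Iwasawa coordinates are $g=xyk$ with
\[ x=1+x_1E_{23}+x_2E_{12}+x_3E_{13},\qquad y=\diag\{y_1y_2,y_1,1\}, \]
and the Haar measure is a multiple of $(y_1y_2)^{-3}\,dx\,dy_1\,dy_2\,dk$.
We set
\[ a_t=\diag\{e^{-t},e^{-t},e^{2t}\},\qquad u(v)=1+v_1E_{13}+v_2E_{23}\quad(v\in\R^2). \]

For a function $f$ on $X$ and an interval $I$, let
\[ \|f\|_{\Lip}=\sup|f|+\sup_{z\in X,\ 0\ne Z\in\mathfrak g}\frac{|f(ze^Z)-f(z)|}{\|Z\|},\qquad A_If(z)=\frac1{|I|}\int_If(za_t)\,dt, \]
and write $A_t=A_{[0,t]}$.
A \emph{test function} is a real $f$ with $\|f\|_{\Lip}\le1$ and $\int f\,dm=0$.
The height of $z=\Gamma g$, with $\det g=1$, is
\[ \hgt(z)=\hgt(g)=\max_{0\ne w\in\Z^3}\max\{|wg|^{-1},|wg^{-T}|^{-1}\}. \]

For an integer matrix $\eta$ of positive determinant, the Hecke operator is
\[ D_\eta\psi(g)=\sum_{\eta'\in\Gamma\backslash\Gamma\eta\Gamma}\psi(\eta'g), \]
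and $\deg D_\eta$ is the number of terms.
A \emph{type} at the prime $p$ is a matrix $\eta=\diag\{p^a,p^b,1\}$ with $1\le a\le4$ and $0\le b\le a$.
The \emph{$p$-neighbors} of $\Gamma g$ are the points $\Gamma\eta\sigma g$, where $\eta$ is a type and $\sigma\in\Gamma$.
This relation is symmetric, and a point has $O(p^8)$ such neighbors.
The neighbor depends only on $\eta$ and on the image of $\sigma$ in
\[ G_q=SL(3,\Z/q\Z),\qquad q=p^4. \]

A \emph{Hecke cusp form} is a smooth vector $\phi$ in an irreducible subrepresentation $\pi$ of $L^2_{\text{cusp}}(X)$ on which the Hecke operators act by scalars.
In particular, right translates of Hecke cusp forms are Hecke cusp forms.
When $\|\phi\|_2=1$ we write $m_\phi=|\phi|^2m$.
The spectral parameters $\mu\in\C^3$ satisfy $\mu_1+\mu_2+\mu_3=0$, and they are normalized so that the Casimir operators
\[ \Delta_1=-\frac12\sum_{i,j}E_{ij}\circ E_{ji},\qquad \Delta_2=\frac13\sum_{i,j,k}E_{ij}\circ E_{jk}\circ E_{ki}+\Delta_1 \]
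act on $\pi$ by $\lambda_1=1-\frac12(\mu_1^2+\mu_2^2+\mu_3^2)$ and $\lambda_2=\mu_1\mu_2\mu_3$.
We say $\phi$ has \emph{weight at most $d$} if it is a sum of vectors in $K$-types of dimension at most $2d+1$.
We say it has \emph{frequency at most $\Theta$} if $\|Z\phi\|_2\le\Theta\|Z\|\,\|\phi\|_2$ for all $Z\in\mathfrak g$.

For $n_1\ge1$ and $n_2\ne0$, the Fourier coefficient of $\phi$ at the character $e(n_1x_1+n_2x_2)$ is
\begin{align}
\label{eq:Fourier}
	\frac{A(n_1,|n_2|)}{n_1|n_2|}\,W_\phi\bigl(\diag\{n_1n_2,n_1,1\}g\bigr),
\end{align}
where $W_\phi$ is the Whittaker function of $\phi$.
The Hecke eigenvalues $A(n_1,n_2)$ are multiplicative, and $A(p^k,p^l)$ is the Schur polynomial of the partition $(k+l,l,0)$ in the Satake parameters; see \cite{Shin} and \cite[chapter 6]{Gold}.

Implied constants are absolute unless we say otherwise.
The letter $c$ denotes a positive absolute constant which may change from line to line.

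\section{The main results}
\label{sect:Main}

The results that we take from the literature are the following.

\begin{thm}
\label{thm:ext}
There are absolute constants $0<\alpha<1$ and $C_0\ge1$ with these properties.
\begin{enumerate}
\item Every Hecke cusp form has $|A(p,1)|\le3p^{2/5}$.

\item If $\eta$ is a type at $p$, then $D_\eta/\deg D_\eta$ has norm $O(p^{-1/3})$ on the functions of mean zero in $L^2(X)$.

\item Let $g\in G$, $s\in\R$, $0<\epsilon\le\rho\le\frac13$ and $g_v=gu(v)a_s$.
Suppose that $\sup_v|wg_v|\ge\rho$ and $\sup_v|wg_v^{-T}|\ge\rho$ for every non-zero $w\in\Z^3$, where $v$ runs over $[0,1]^2$.
Then the set of $v\in[0,1]^2$ with $\hgt(g_v)>1/\epsilon$ has measure $O((\epsilon/\rho)^\alpha)$.

\item For a test function $f$, a point $z\in X$ and $s\ge0$,
\[ \int_{[0,1]^2}f(zu(v)a_s)\,dv\ll\hgt(z)^{1/\alpha}e^{-\alpha s}. \]

\item If a Zariski-dense subgroup of $\Gamma$ has a symmetric generating set whose elements have norm at most $M$, then it surjects onto $SL(3,\F_p)$ for every prime $p>(2M)^{C_0}$.

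\item If $p$ is large and $S$ generates $SL(3,\F_p)$, then either $S^3=SL(3,\F_p)$ or $|S^3|\gg|S|^{1+\alpha}$.

\item Let $\lambda$ be a symmetric probability measure on a finite group, and suppose $\|\lambda*\lambda\|_2>M^{-1}\|\lambda\|_2$ with $M\ge2$.
Then there is a symmetric set $S\ni1$ such that $S^2$ is covered by $M^{O(1)}$ translates of $S$, $|S|\le M^{O(1)}\|\lambda\|_2^{-2}$, and $\lambda(gS)\ge M^{-O(1)}$ for some $g$.
\end{enumerate}
\end{thm}

Part 1 is in \cite{LRS}, and part 2 is a weak form of the bound of Clozel, Oh and Ullmo \cite{COU}.
Part 3 is \cite[theorem 5.2]{KM98}, applied to a lattice and its dual.
Part 4 is \cite[theorem 2.3]{KM12}.
That theorem is stated for smooth, compactly supported functions, and our version follows by smoothing and by cutting off the cusp with part 3.
Part 5 is quantitative strong approximation \cite[theorem 2.3]{Br}.
Part 6 combines Helfgott's theorem \cite{Hel} with the result of Gowers, Nikolov and Pyber \cite{NP} for large sets.
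Part 7 is the Balog--Szemer\'edi--Gowers lemma in the form \cite[lemma 1.4.1]{Tao1}.

\subsection{The mass of a cusp form}
In section \ref{sect:QUEProof}, we prove

\begin{thm}
\label{thm:QUE}
There is an absolute constant $c>0$ with the following property.
Let $\phi$ be a Hecke cusp form with $\|\phi\|_2=1$ and spectral parameters $\mu$, and set $T=100+\|\mu\|$.
If $\phi$ has weight at most $CT$, then every bounded Lipschitz function $f$ on $X$ satisfies
\[ \int_Xf\,|\phi|^2\,dm=\int_Xf\,dm+O_C\left(\frac{\|f\|_{\Lip}}{(\log\log T)^{c}}\right). \]
\end{thm}

We do not assume that $f$ has compact support, so the theorem includes the statement that no mass escapes.

Now let $\Phi=(\Phi_{-d},\ldots,\Phi_d)$ be a vector-valued Hecke cusp form of minimal weight $d$ in the sense of \cite{But}.
Its mass $|\Phi|^2=\sum_j|\Phi_j|^2$ is a function on $\Gamma\backslash G/K$.
By \cite[theorem 3]{But}, either $d\le1$ or $\mu=(\frac{d-1}2+it,-\frac{d-1}2+it,-2it)$ with $t$ real.
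In all cases $d\le2\|\mu\|+1$, so we may apply the theorem to each $\Phi_j$ with $C=2$.

\begin{cor}
\label{cor:Min}
Let $\Phi$ be a Hecke cusp form of minimal weight $d\ge0$ and spectral parameters $\mu$, with $\int|\Phi|^2\,dm=1$.
For a bounded Lipschitz function $f$ on $\Gamma\backslash G/K$,
\[ \int f\,|\Phi|^2\,dm=\int f\,dm+O\left(\frac{\|f\|_{\Lip}}{\bigl(\log\log(100+d+\|\mu\|)\bigr)^{c}}\right), \]
with an absolute implied constant.
\end{cor}

For example, the symmetric square of a holomorphic eigenform of weight $k$ has $d=2k-1$ and $t=0$.
Its mass on $\Gamma\backslash G/K$ therefore equidistributes with error $O((\log\log k)^{-c})$.

\subsection{The orbit of a typical point}
The arithmetic content of theorem \ref{thm:QUE} lies in the next statement, which does not involve the spectral parameters.
It is proved in section \ref{sect:OrbitProof}.

\begin{thm}
\label{thm:Orbit}
Let $N\ge2$, and let $\phi$ be a Hecke cusp form with $\|\phi\|_2=1$ and frequency at most $e^{N^2}$.
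Then every test function $f$ satisfies
\[ \int_X\left|\frac1N\int_0^Nf(za_t)\,dt\right|dm_\phi(z)\ll(\log N)^{-1/6}. \]
\end{thm}

\section{Background}

\subsection{The Siegel set}
The set $\mathfrak S$ of $xyk$ with $|x_i|\le\frac12$ and $y_1,y_2\ge\frac{\sqrt3}2$ covers $X$ at least once and at most $O(1)$ times.
For $g\in\mathfrak S$, normalized to have determinant one,
\begin{align}
\label{eq:Height}
	1\ll\hgt(g)\asymp\max\{\|g\|,\|g^{-1}\|\}\ll\max\{y_1,y_2\}.
\end{align}
In particular, $\hgt$ is integrable on $X$.
We fix a Borel set of representatives for $X$ inside $\mathfrak S$.

\subsection{A large Hecke eigenvalue}
Let $D$ and $D'$ be the Hecke operators of $\diag\{p,1,1\}$ and $\diag\{p^2,p,1\}$, and let $n=p^2+p+1$.
Then $\deg D=n$, $\deg D'=n^2-n$ and $D'=DD^*-n$.
If $D\phi=\theta\phi$, then either $|\theta|^2\ge n/2$, or the eigenvalue $|\theta|^2-n$ of $D'$ has absolute value at least $n/2$.
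So for each $\phi$ and $p$ we may choose $D_p\in\{D,D'\}$ with
\begin{align}
\label{eq:Amp}
	D_p\phi=\theta_p\phi,\qquad|\theta_p|\ge\tfrac12\sqrt{\deg D_p}\ge\tfrac p2.
\end{align}
The Cauchy--Schwarz inequality then gives the pointwise bound
\begin{align}
\label{eq:Recur}
	|\phi|^2\le4D_p\bigl(|\phi|^2\bigr).
\end{align}

\subsection{Entropy}
We write $\HH$ for Shannon entropy.
Let $\omega_1,\ldots,\omega_R$ be random variables with finitely many values, let $\PP$ be their joint law, and let $\PP'$ be the product of their individual laws.
The relative entropy of $\PP$ with respect to $\PP'$ is $\sum_j\HH(\omega_j)-\HH(\omega_1,\ldots,\omega_R)$.
It does not increase when we retain only whether an event $\mathcal S$ occurs.
Hence
\begin{align}
\label{eq:Entropy}
	\PP(\mathcal S)\log\frac1{\PP'(\mathcal S)}\le\sum_j\HH(\omega_j)-\HH(\omega_1,\ldots,\omega_R)+\log2.
\end{align}

\subsection{Expansion and large deviations}
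We need two estimates of a standard kind, in forms suited to our application.
Their proofs are in appendices \ref{app:BG} and \ref{app:LD}.

\begin{lem}
\label{lem:BG}
For each $0<\delta<1$ there is a $\kappa>0$ such that the following holds for all sufficiently large primes $p$.
Let $\nu$ be a positive measure of mass at most one on $G_q$, $q=p^4$.
Suppose its reduction modulo $p$ gives mass at most $p^{-\delta}$ to each coset of each proper subgroup of $SL(3,\F_p)$.
Then convolution by $\nu$ has norm at most $p^{-\kappa}$ on the functions of mean zero in $\ell^2(G_q)$.
\end{lem}

\begin{lem}
\label{lem:LD}
Let $f$ be a test function.
If $\beta>0$ is smaller than an absolute constant and $t\ge\beta^{-4}$, then
\[ m\{z:|A_tf(z)|\ge\beta\}\le e^{-c\beta^3t}. \]
\end{lem}

\section{The mass in the cusp}
\label{sect:Cusp}

The following bound says nothing at bounded heights, but we will only use it at heights much larger than any power of $\log\Theta$.

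\begin{prop}
\label{prop:Cusp}
Let $\phi$ be a Hecke cusp form with $\|\phi\|_2=1$ and frequency at most $\Theta$, where $\Theta\ge2$.
Then for $Y\ge1$,
\[ m_\phi\{z:\hgt(z)>Y\}\ll Y^{-1/20}\log\Theta. \]
\end{prop}

\begin{proof}
We may assume $Y$ is large.
Passing to the dual form exchanges $y_1$ and $y_2$.
So by \eqref{eq:Height}, it is enough to bound the mass of the part $y_1\ge Y$ of $\mathfrak S$.

Let $h_r=\diag\{r,r,1\}$.
For $\xi\in\Z^2$, set
\[ \phi^\xi(g)=\int_{[0,1]^2}\phi(u(v)g)e(-\xi\cdot v)\,dv, \]
which vanishes for $\xi=0$ by cuspidality.
For primitive $\xi$ and $n\ge1$, set $b_\xi(n,g)=n\,\phi^{n\xi}(h_{1/n}g)$.
Choose $\gamma$ in the upper-left copy of $SL(2,\Z)$ with bottom row $\xi$.
Expanding in $x_2$ and using \eqref{eq:Fourier} gives
\[ b_\xi(n,g)=\sum_{n_2\ne0}\frac{A(n,|n_2|)}{|n_2|}\,W_\phi\bigl(\diag\{n_2,1,1\}\gamma g\bigr). \]
For each $l$, the sequence $k\mapsto A(p^k,p^l)$ satisfies the linear recurrence whose characteristic roots are the Satake parameters.
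The coefficients of this recurrence have absolute values $1$, $|A(p,1)|$, $|A(p,1)|$, $1$.
It passes to $k\mapsto b_\xi(np^k,g)$, so part 1 of theorem \ref{thm:ext} gives
\[ |b_\xi(n,g)|^2\ll p^{4/5}\sum_{j=1}^3|b_\xi(np^j,g)|^2. \]
Average this over the primes $p\le Y^{1/3}$.
An integer $n'$ has $O(\log n')$ representations as $np^j$, and $\log n'\ll\log\Theta+(n'/\Theta)^2$.
Therefore, for every $r>0$,
\begin{align}
\label{eq:Growth}
	\sum_{n\le r/Y}|b_\xi(n,g)|^2\ll Y^{-1/20}\sum_{n\le r}\Bigl(\log\Theta+\frac{n^2}{\Theta^2}\Bigr)|b_\xi(n,g)|^2.
\end{align}

Write an element of $\mathfrak S$ as $u(v)h_rg'$, with $r=y_1$ and $g'=(1+x_2E_{12})\diag\{y_2,1,1\}k$.
By Parseval's identity and the substitution $r\mapsto r/n$,
\[ \int_Y^\infty\!\!\int_{[0,1]^2}|\phi(u(v)h_rg')|^2\,dv\,\frac{dr}{r^3}=\sum_{\xi\text{ primitive}}\int_0^\infty\sum_{n\le r/Y}|b_\xi(n,h_rg')|^2\,\frac{dr}{r^3}. \]
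We apply \eqref{eq:Growth} and reverse the substitution.
Since $n\le|n\xi|$, the result is
\[ \ll Y^{-1/20}\int_1^\infty\!\!\int_{[0,1]^2}\Bigl(\log\Theta\,|\phi(u(v)h_rg')|^2+\Theta^{-2}|\nabla_v\phi(u(v)h_rg')|^2\Bigr)\,dv\,\frac{dr}{r^3}. \]
The derivatives in $v$ are the right derivatives along $(h_rg')^{-1}E_{i3}h_rg'$, $i=1,2$, and these matrices are bounded on $\mathfrak S$.
Integrating over $g'$ finishes the proof.
\end{proof}

\section{The mass of a tube}
\label{sect:Tube}

Let
\[ B_t=\{b\in G:\|a_{-s}ba_s-1\|\le\tfrac1{10}\text{ for }0\le s\le t\}. \]
The set $\Gamma gB_t$ is a thin tube around a piece of an orbit of $GL(2,\R)$, the centralizer of $a_t$.
Such a tube can have many Hecke returns, but we will see that this forces its orbit into the cusp.

\begin{prop}
\label{prop:Tube}
Let $t$ be large, and suppose $\hgt(ga_s)\le e^{t/100}$ for $0\le s\le t$.
Then every Hecke cusp form with $\|\phi\|_2=1$ satisfies
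\[ m_\phi(\Gamma gB_t)\ll te^{-t/100}. \]
\end{prop}

\begin{proof}
For a $3\times3$ matrix $\zeta$, define the submultiplicative norm
\[ \|\zeta\|_*=\max_{0\le s\le t}\|(ga_s)^{-1}\zeta\,ga_s\|. \]
We first claim that
\begin{align}
\label{eq:Singular}
	\|\zeta\|_*\ge e^{t/6}\quad\text{for every non-zero, singular integer matrix }\zeta.
\end{align}
Suppose $\zeta$ has rank one, say $\zeta=w'^Tw$ with $w,w'\in\Z^3$.
Then $|w'(ga_s)^{-T}|\,|wga_s|\le\|\zeta\|_*$, so $|wga_s|\le e^{t/100}\|\zeta\|_*$ at $s=0$ and $s=t$.
Each coordinate of $wga_{t/2}$ is at most $e^{-t/2}$ times its size at one of these two times.
Hence
\[ e^{-t/100}\le|wga_{t/2}|\le2e^{-t/2+t/100}\|\zeta\|_*, \]
and $\|\zeta\|_*\ge e^{t/3}$.
If $\zeta$ has rank two, its adjugate has rank one and norm at most $\|\zeta\|_*^2$.
This proves \eqref{eq:Singular}.

Let $P=e^{t/100}$, and let $\mathcal P$ be the set of primes in $[P,2P]$.
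For $p,p'\in\mathcal P$, the operator $D_pD_{p'}^*$ is a sum over cosets of integer matrices with a single determinant $n$, which divides $(pp')^3$.
Call an integer matrix $\eta$ of determinant $n$ a \emph{return} if $n^{-1/3}\eta\in gB_tB_t^{-1}g^{-1}$.
A return has $\|\eta\|_*\le2n^{1/3}\ll P^2$.
We show that there are $O(1)$ returns.

Let $\eta$ and $\eta'$ be returns.
After conjugation by $ga_{t/2}$, their entries at $(i,3)$ and $(3,i)$, for $i=1,2$, are $O(P^2e^{-3t/2})$.
So the last row of their commutator is $O(P^4e^{-3t/2})$, and the other rows are $O(P^4)$.
The integer $\det(\eta\eta'-\eta'\eta)$ is therefore zero, and \eqref{eq:Singular} shows that $\eta$ and $\eta'$ commute.
Similarly, if $\eta$ has a rational eigenvalue $l$, then $l\in\Z$ and \eqref{eq:Singular} gives $\eta-l=0$.
Thus the non-scalar returns have irreducible characteristic polynomials, and they all lie in one cubic field.
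There they are algebraic integers of norm $n$ whose conjugates are all of size $\asymp n^{1/3}$.
The field has $O(1)$ ideals of norm $n$.
Two returns generating the same ideal differ by a unit with bounded conjugates, and there are $O(1)$ of those.

Now set $\mathcal A=|\mathcal P|^{-1}\sum_{p\in\mathcal P}\theta_p^{-1}D_p$, so that $\mathcal A\phi=\phi$.
If $\chi$ is multiplication by the indicator function of $\Gamma gB_t$, then
\[ m_\phi(\Gamma gB_t)=\|\chi\mathcal A\phi\|_2^2\le\|\chi\mathcal A\mathcal A^*\chi\|. \]
A coset which takes a given point of $gB_t$ into $\Gamma gB_t$ contains a return.
It occurs in $D_pD_{p'}^*$ at most once if $p\ne p'$, and at most $\deg D_p$ times if $p=p'$.
By Schur's test and \eqref{eq:Amp}, the last norm is
\[ \ll|\mathcal P|^{-2}\bigl(|\mathcal P|+|\mathcal P|^2P^{-2}\bigr)\ll\frac{\log P}P.\qedhere \]
\end{proof}

\section{Long orbits modulo $p$}
\label{sect:Orbits}

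\subsection{Zariski density}
We begin by showing that a large supply of long orbit segments cannot be confined to a coset of a proper algebraic subgroup.
Apart from one case that is excluded by counting, such a subgroup would carry a small integral invariant along the orbit, and the flow stretches every such invariant.

\begin{lem}
\label{lem:Dense}
There is an absolute constant $J$ such that the following holds for large $t$.
Let $g_0,\ldots,g_J\in G$ satisfy $\|g_j^{\pm1}\|\le e^{t/10}$.
For $1\le j\le J$, let $S_j\subset\Gamma$ be a set of at least $e^{t/500}$ elements, all congruent modulo $3$ and all of the form
\begin{align}
\label{eq:Straight}
	g_{j-1}\,b\,a_t\,b'\,g_j^{-1},\qquad\|b-1\|,\|b'-1\|\le10^{-3}.
\end{align}
Then the elements $\gamma'\gamma^{-1}$, with $\gamma,\gamma'\in S_1\cdots S_J$, generate a Zariski-dense subgroup of $SL(3)$.
\end{lem}

\begin{proof}
Let $V_1$, $V_2$ and $V_3$ be the standard representation, its dual, and the representation on quadratic forms.
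We write each as a right action and give each its usual lattice.
The eigenvalues of $a_t$ on these spaces are $e^{kt}$, where $k$ lies in $\{-1,2\}$, $\{1,-2\}$ and $\{-2,1,4\}$, respectively.
None of these exponents is zero, so each vector splits as $w=w^++w^-$ into an expanding and a contracting part.
If $|w^+|\ge|w^-|$, then $wba_tb'$ satisfies the same inequality and has length at least $e^{t/2}|w|$.
If $|w^-|\ge|w^+|$, the corresponding statement holds for $w(ba_tb')^{-1}$.
So we have:
\begin{quote}
$(*)$ Given $k$ matrices $ba_tb'$ to be applied forward and $k$ to be applied backward, one of the two products stretches $w$ by at least $e^{kt/2}$.
\end{quote}

Let $M$ be a large absolute constant and $J=(2M+1)^{13}$.
For an interval of indices $\mathcal I=[i,j]$, let $\Lambda_{\mathcal I}$ be generated by the $\gamma'\gamma^{-1}$ with $\gamma,\gamma'\in S_i\cdots S_j$.
This group is non-trivial, and its elements are congruent to $1$ modulo $3$.
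It is therefore torsion-free, and it fixes pointwise any rational line of $V_1$, $V_2$ or $V_3$ that it preserves.
Fix $\gamma_j\in S_j$ for each $j$.
If $\mathcal I'\subset\mathcal I$ begins at $i'$, then
\begin{align}
\label{eq:Nested}
	(\gamma_i\cdots\gamma_{i'-1})\Lambda_{\mathcal I'}(\gamma_i\cdots\gamma_{i'-1})^{-1}\subset\Lambda_{\mathcal I}.
\end{align}
So the dimension of the space of $\Lambda_{\mathcal I}$-fixed vectors in $V_1\oplus V_2\oplus V_3$ can only increase when $\mathcal I$ shrinks.

Starting from $[1,J]$, cut the current interval into $2M+1$ equal parts, and move to a part with a larger fixed space if there is one.
The dimension is at most $12$.
So we stop at an interval $\mathcal I$ whose $2M+1$ parts, each of length $\ell\ge1$, have fixed spaces of the same dimension as that of $\mathcal I$.
By \eqref{eq:Nested}, the products of the $\gamma_j$ carry the three fixed spaces of $\mathcal I$ \emph{onto} those of each part.

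Suppose the lemma fails.
Then $\Lambda=\Lambda_{\mathcal I}$ is not Zariski dense.
We claim that $\Lambda$ has a non-zero fixed vector in $V_1$ or $V_2$, or else its fixed space in $V_3$ is a line.
If the first alternative fails, then $\Lambda$ acts irreducibly on $\Q^3$.
Let $H$ be the identity component of its Zariski closure and $\Lambda^0=\Lambda\cap H$.
By Clifford's theorem, there are three cases.

If $\Q^3$ is a sum of three $\Lambda^0$-invariant lines, then $\Lambda^0$ is trivial.
So $\Lambda$ is finite, and hence trivial, which is not the case.

If $\Lambda^0$ is irreducible but not absolutely irreducible, it spans a cubic field $E$, and $\Lambda\cap E$ has index at most $3$ in $\Lambda$.
The quotients of elements of $S_i$ then give at least $|S_i|/3$ units of $E$ with all conjugates at most $e^{6t}$.
There are only $O(t^2)$ such units, uniformly in $E$, because the logarithms of the units form a lattice of rank at most two whose shortest vector is $\gg1$.
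So this case does not occur either.

If $\Lambda^0$ is absolutely irreducible, then $H$ is the special orthogonal group of a non-degenerate form.
Its fixed space in $V_3$ is a rational line, which $\Lambda$ preserves and therefore fixes.
This proves the claim.

Take the top exterior power of the fixed space given by the claim.
A fixed space in $V_1$ or $V_2$ has dimension at most two, and $\bigwedge^2$ exchanges $V_1$ and $V_2$.
So in every case we get a rational line in one of $V_1,V_2,V_3$.
Let $w_{i-1}$ be a primitive integer vector on it, and set $w_j=w_{j-1}\gamma_j$.
If a part $\mathcal I'$ begins at $i'$, then $w_{i'-1}$ is the primitive Pl\"ucker vector of a fixed space of $\Lambda_{\mathcal I'}$.
That space is defined by linear equations with integer coefficients of size $e^{O(\ell t)}$.
By Cramer's rule,
\[ |w_{i'-1}|\le e^{C_1\ell t}, \]
where $C_1$ does not depend on $M$.
On the other hand, \eqref{eq:Straight} gives $w_jg_j=w_{j-1}g_{j-1}ba_tb'$.
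Apply $(*)$ at the beginning of the middle part, with $k=M\ell$.
At the beginning of either the first or the last part, we find $|w_{i'-1}|\ge e^{M\ell t/2-t}$.
This is a contradiction once $M>2C_1+2$.
\end{proof}

\subsection{The code of an orbit}
From here to the end of section \ref{sect:OrbitProof}, we fix $\phi$, $f$ and $N$ as in theorem \ref{thm:Orbit}, and we assume $N$ is large.
Set
\[ \beta=(\log N)^{-1/6},\qquad R=\lceil\beta^{-5}\rceil,\qquad Y=\exp(N^{1/4}). \]
Let $L$ be the largest integer with $R^L\le\sqrt N$, so that $L\gg\log N/\log\log N$.
For $0\le i\le L$, cut $[0,N]$ into intervals of length $t_i=R^{i-L}N\ge\sqrt N$.
These are the intervals of \emph{level} $i$.
An interval of level $i+1$ is the union of $R$ intervals of level $i$, its \emph{children}.

Let $X_0$ be the set of $z$ with $\hgt(za_\tau)\le Y$ for all $\tau\in[0,N]$.
The translates $\phi(\cdot\,a_{-\tau})$ have frequency at most $e^{N^2+3N}$, and the height changes by a bounded factor in unit time.
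Applying proposition \ref{prop:Cusp} at the integer times gives
\begin{align}
\label{eq:X0}
	m_\phi(X\setminus X_0)\ll N^3Y^{-1/20}\ll\beta.
\end{align}
Let $\PP$ be the measure $m_\phi$ conditioned on $X_0$.
All entropies below refer to $\PP$.

By \eqref{eq:Height}, we can divide the representatives of height at most $Y$ into $Y^{O(1)}$ Borel \emph{cells}, so that $\|g^{-1}g'-1\|\le1/Y$ whenever $g$ and $g'$ share a cell.
For $z\in X_0$, let $z(\tau)\in G$ be the representative of $za_\tau$.
For one of our intervals $I=[\tau,\tau+t]$, define $\gamma_I(z)\in\Gamma$ and the \emph{code} $\omega_I(z)$ by
\[ z(\tau)a_t=\gamma_I(z)\,z(\tau+t),\qquad\omega_I(z)=\bigl(\text{cell of }z(\tau),\ \gamma_I(z),\ \text{cell of }z(\tau+t)\bigr). \]
We have $\|\gamma_I^{\pm1}\|\le e^{3t}$, so $\omega_I$ takes $e^{O(t)}$ values and $\HH(\omega_I)\ll|I|$.

The codes of the children of $I$ determine the code of $I$.
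So for $I$ of positive level, the quantity
\[ \delta_I=\sum_{I'\text{ child of }I}\HH(\omega_{I'})-\HH(\omega_I) \]
is an upper bound for the relative entropy in \eqref{eq:Entropy}, taken for the codes of the children.
The sum of these quantities over all positive levels telescopes:
\begin{align}
\label{eq:Telescope}
	\sum_I\delta_I\le\sum_{I\text{ of level }0}\HH(\omega_I)\ll N.
\end{align}

Suppose $z$ and $z'$ have the same code on $I$, and let $b=z(\tau)^{-1}z'(\tau)$.
Then both $b$ and $a_{-t}ba_t=z(\tau+t)^{-1}z'(\tau+t)$ are within $1/Y$ of the identity.
Each entry of $a_{-s}ba_s$ is monotone in $s$, so
\begin{align}
\label{eq:Shadow}
	\|a_{-s}ba_s-1\|\le3/Y\qquad(0\le s\le t).
\end{align}
In particular $b\in B_t$.
Proposition \ref{prop:Tube}, applied to $\phi(\cdot\,a_{-\tau})$, now shows that every value $\omega$ satisfies
\begin{align}
\label{eq:Atom}
	\PP(\omega_I=\omega)\le e^{-|I|/200}.
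\end{align}

\subsection{The spectral gap}
Let $C_2=100JC_0$.
For each $0\le i<L$, choose a prime
\[ e^{C_2t_i}\le p_i\le2e^{C_2t_i}. \]

\begin{prop}
\label{prop:Gap}
Let $I_1,\ldots,I_J$ be intervals of level $i<L$, and let $\mathfrak c_0,\ldots,\mathfrak c_J$ be cells.
Define measures on $\Gamma$ by
\begin{align}
\label{eq:nu}
	\nu_j(\gamma)=\PP\bigl(\omega_{I_j}=(\mathfrak c_{j-1},\gamma,\mathfrak c_j)\bigr).
\end{align}
Then $\nu_1*\cdots*\nu_J$ has norm at most $p_i^{-\kappa}$ on the functions of mean zero in $\ell^2(G_q)$, $q=p_i^4$, where $\kappa>0$ is absolute.
\end{prop}

\begin{proof}
Write $t=t_i$ and $p=p_i$.
By lemma \ref{lem:BG}, it is enough to show that the convolution gives mass at most $Je^{-t/400}$ to each coset $Hg$ of each proper subgroup $H$ of $SL(3,\F_p)$.

Each $\nu_j$ defines a transition matrix on $H\backslash SL(3,\F_p)$ whose row and column sums are at most one.
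The mass of $Hg$ is the total weight of the $J$-step paths from $H$ to $Hg$.
Consider the paths whose $j$-th transition has weight less than $e^{-t/400}$.
Their total weight is at most $e^{-t/400}$, as we see by using the row sums before step $j$ and the column sums after it.
So if the bound fails, there is a path all of whose transitions have weight at least $e^{-t/400}$.

By \eqref{eq:Atom}, at least $e^{t/400}$ elements in the support of $\nu_j$ make the $j$-th transition of this path.
Among them we can choose a set $S_j$ of at least $e^{t/500}$ elements which are congruent modulo $3$.
They have the form \eqref{eq:Straight}, with $g_j$ any element of $\mathfrak c_j$.
All of $S_1\cdots S_J$ reduces into $Hg$, so the group of lemma \ref{lem:Dense} reduces into $H$.
But that group is Zariski dense and its generators have norm at most $e^{6Jt}$.
This contradicts part 5 of theorem \ref{thm:ext}.
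\end{proof}

\subsection{The neighbors of a typical orbit}
We call $z'$ a \emph{relative of $z$ at level $i$} if it is a $p_i$-neighbor of $z$, or a $p_{i'}$-neighbor of such a neighbor for some $i'<i$.

\begin{prop}
\label{prop:Neighbors}
For each interval $I$ of level $i+1$ there is a set $\mathcal E_I\subset X_0$ with
\[ \PP(\mathcal E_I)\ll\frac{\delta_I+1}{\beta^4|I|}, \]
such that $|A_If(z')|\le3\beta$ whenever $z'$ is a relative at level $i$ of a point of $X_0\setminus\mathcal E_I$.
\end{prop}

\begin{proof}
Write $t=t_i$, $p=p_i$ and $q=p^4$.
Let $I_j=[\tau_{j-1},\tau_j]$, for $1\le j\le R$, be the children of $I$.

\subsubsection*{The bad neighbors}
Let $E=\{z:|A_tf(z)|\ge\beta\}$.
Let $E'$ consist of $E$ and all $p_{i'}$-neighbors of its points, for $i'<i$.
Since $R\ge\beta^{-5}$, lemma \ref{lem:LD} gives
\[ m(E')\ll e^{8C_2t/R}\,m(E)\le e^{-c\beta^3t}. \]
Let $\Omega=\{b\in G:\|b-1\|\le e^{-4t}\}$.
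For each value $\omega$ of $\omega_{I_j}$, choose a point $z$ with this code and set $g_\omega=z(\tau_{j-1})$.
Define
\[ \mathcal B_j(\omega)=\{\sigma\in G_q:\Gamma\eta\sigma g_\omega\Omega\subset E'\text{ for some type }\eta\text{ at }p\}. \]
For a given $\eta$, the proportion of $\sigma$ with this property is at most the infimum of $D_\eta1_{E'}/\deg D_\eta$ on $\Gamma g_\omega\Omega$.
The set $g_\omega\Omega$ injects into $X$ by \eqref{eq:Height}, so its image has measure $\gg e^{-32t}$.
Part 2 of theorem \ref{thm:ext} bounds the infimum by $m(E')+O(p^{-1/3}e^{16t})$.
Thus
\begin{align}
\label{eq:Sparse}
	|\mathcal B_j(\omega)|\le\rho\,|G_q|,\qquad\rho=e^{-c\beta^3t}.
\end{align}

Consider the sequences $(\omega_1,\ldots,\omega_R)$ in which $\omega_j=(\mathfrak c_{j-1},\gamma_j,\mathfrak c_j)$ is a value of $\omega_{I_j}$, so that adjacent cells match.
Let $\mathcal S$ be the set of these for which some $\sigma\in G_q$ satisfies
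\begin{align}
\label{eq:Bad}
	\sigma\gamma_1\cdots\gamma_{j-1}\in\mathcal B_j(\omega_j)
\end{align}
for at least $\beta R$ indices $j$.
We let $\mathcal E_I$ be the set of $z\in X_0$ whose sequence of codes lies in $\mathcal S$.

Let $z\in X_0\setminus\mathcal E_I$, and let $z'$ be a relative reached through the $p$-neighbor $\Gamma\eta\sigma z(\tau_0)a_{-\tau_0}$.
At time $\tau_{j-1}$, this neighbor has moved to $\Gamma\eta\sigma\gamma_1\cdots\gamma_{j-1}z(\tau_{j-1})$.
Suppose $|A_{I_j}f(z')|\ge2\beta$.
Each element of $g_{\omega_j}\Omega$ is $z(\tau_{j-1})b$, where $a_{-s}ba_s=1+O(1/Y)$ for $0\le s\le t$ by \eqref{eq:Shadow}.
Right translation by $b$ therefore changes $A_tf$ by $O(1/Y)$, so $z'a_{\tau_{j-1}}b\in E$.
As right translation respects the neighbor relation, \eqref{eq:Bad} holds at $j$.
This happens for fewer than $\beta R$ indices, and hence $|A_If(z')|\le3\beta$.

\subsubsection*{The independent model}
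Let $\PP'$ be the product of the laws of the $\omega_{I_j}$.
We estimate $\PP'(\mathcal S)$.
Any set of $\beta R$ indices contains a subset $\mathcal J$ of size at least $(\beta R-J)/(J+1)$ whose elements exceed $J$ and differ pairwise by more than $J$.
Fix such a set $\mathcal J$, and fix the cells $\mathfrak c_0,\ldots,\mathfrak c_R$.
There are $Y^{O(R)}$ ways to make these choices.

With $\nu_j$ as in \eqref{eq:nu}, define operators on $\ell^2(G_q)$ by
\[ (P_j\psi)(\sigma)=\sum_\gamma\nu_j(\gamma)\psi(\sigma\gamma)\times\begin{cases}1&\text{if }j\notin\mathcal J,\\ 1_{\mathcal B_j(\mathfrak c_{j-1},\gamma,\mathfrak c_j)}(\sigma)&\text{if }j\in\mathcal J.\end{cases} \]
Each has norm at most one.
The value $(P_1\cdots P_R1)(\sigma)$ is the $\PP'$-probability that the cells are as chosen and that \eqref{eq:Bad} holds for all $j\in\mathcal J$.
Its sum over $\sigma$ is at most $|G_q|\,\|P_1\cdots P_R\|$.

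Let $\Pi$ be the orthogonal projection onto the constants.
For $j\in\mathcal J$, \eqref{eq:Sparse} gives $\|\Pi P_j\|\le\rho^{1/2}$.
Together with proposition \ref{prop:Gap}, this implies
\[ \|P_{j-J}\cdots P_{j-1}P_j\|\le\rho^{1/2}+p^{-\kappa}\le e^{-c\beta^3t}. \]
These strings of operators are disjoint for different $j\in\mathcal J$, so
\[ \PP'(\mathcal S)\le Y^{O(R)}p^{32}e^{-c\beta^4Rt}. \]
We have $\log Y=o(\beta^4t)$, $\log p\ll t$ and $\beta^4R\ge1/\beta$.
Hence $\PP'(\mathcal S)\le e^{-c\beta^4|I|}$ for large $N$, and the bound for $\PP(\mathcal E_I)$ follows from \eqref{eq:Entropy}.
\end{proof}

\section{The distribution of the cusp forms}

\subsection{From the neighbors to the orbit}
\label{sect:OrbitProof}
We can now prove theorem \ref{thm:Orbit}.
Let $\tau\in[0,N]$ not be an endpoint of one of our intervals.
For $0\le i<L$, let $I_i(\tau)$ be the interval of level $i+1$ containing $\tau$.
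Set
\[ \mathcal Z(\tau)=\{z\in X_0:|A_{I_i(\tau)}f(z)|>3\beta\text{ for all }i\},\qquad\mathcal Z_i=\mathcal Z(\tau)\setminus\mathcal E_{I_i(\tau)}. \]
We claim that
\begin{align}
\label{eq:Disjoint}
	\sum_{0\le i<L}D_{p_i}^*1_{\mathcal Z_i}\le1
\end{align}
at every point $\Gamma g$.

If not, two different terms of the sum are non-zero.
That is, there are $i'\le i$ and cosets $\Gamma\eta$ of $D_{p_i}^*$ and $\Gamma\eta'$ of $D_{p_{i'}}^*$, distinct if $i=i'$, with
\[ z=\Gamma\eta g\in\mathcal Z_i,\qquad z'=\Gamma\eta'g\in\mathcal Z_{i'}. \]
If $i'<i$, then $\Gamma g$ is a $p_i$-neighbor of $z$, and $z'$ is a $p_{i'}$-neighbor of $\Gamma g$.
If $i'=i$, then $\eta'\eta^{-1}$ has determinant one and is not in $\Gamma$, while both it and its inverse become integral after multiplication by $p_i^2$.
Up to a scalar it therefore lies in the double coset of a type, and $z'$ is a $p_i$-neighbor of $z$.
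In both cases $z'$ is a relative of $z$ at level $i$.
Proposition \ref{prop:Neighbors} gives $|A_{I_i(\tau)}f(z')|\le3\beta$, which contradicts $z'\in\mathcal Z(\tau)$.

By \eqref{eq:Recur} and \eqref{eq:Disjoint},
\[ \sum_im_\phi(\mathcal Z_i)\le4\int_X|\phi|^2\sum_iD_{p_i}^*1_{\mathcal Z_i}\,dm\le4. \]
Hence $L\,m_\phi(\mathcal Z(\tau))\le4+\sum_i\PP(\mathcal E_{I_i(\tau)})$.
We average over $\tau$ and apply proposition \ref{prop:Neighbors} and \eqref{eq:Telescope}.
There are $O(\sqrt N)$ intervals in all, so
\begin{align}
\label{eq:ZBound}
	\frac1N\int_0^Nm_\phi(\mathcal Z(\tau))\,d\tau\ll\frac1L\Bigl(1+\frac1{\beta^4N}\sum_I(\delta_I+1)\Bigr)\ll\frac1{\beta^4L}\ll\beta.
\end{align}

Finally, fix $z\in X_0$, and consider the maximal intervals $I$ of positive level with $|A_If(z)|\le3\beta$.
Apart from endpoints, they are disjoint and cover exactly the $\tau$ with $z\notin\mathcal Z(\tau)$.
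Therefore
\[ |A_Nf(z)|\le3\beta+\frac1N\int_0^N1_{\mathcal Z(\tau)}(z)\,d\tau. \]
Theorem \ref{thm:Orbit} follows on integrating over $z$ and using \eqref{eq:X0} and \eqref{eq:ZBound}.

\subsection{From the orbit to the mass}
\label{sect:QUEProof}
It remains to prove theorem \ref{thm:QUE}.
We split $\phi$ into pieces whose mass is nearly invariant under a conjugate of $a_t$.
This is a version of the microlocal lift of \cite{SV1}, in the spirit of the localized vectors of Nelson and Venkatesh \cite{NV}.
In this section, implied constants may depend on $C$, though exponents do not.

We may assume that $T$ is large and that $f$ is a test function.
After smoothing, at a cost of $O(T^{-1/100})$, we may also assume that the derivatives of $f$ of order at most three are $O(T^{3/100})$.
The elliptic Laplacian of $G$ is a linear combination of $\Delta_1$ and the Laplacian of $K$.
Its eigenvalues on the $K$-types of $\phi$ are $O(T^2)$, so the usual elliptic estimate \cite{Nel} gives
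\begin{align}
\label{eq:Sobolev}
	\|\mathcal D\phi\|_2\ll_{\mathcal D}T^{\deg\mathcal D}
\end{align}
for each $\mathcal D$ in the enveloping algebra.

Fix a real $\chi_0\in C_c^\infty(\mathfrak g)$ with $\int\chi_0^2=1$, and set $\chi(Z)=T^2\chi_0(T^{1/2}Z)$.
For $\xi\in\mathfrak g$, define the Hecke cusp form
\[ \phi_\xi(z)=\int_{\mathfrak g}\chi(Z)\,\phi(ze^Z)\,e^{-i\Tr(\xi Z)}\,dZ. \]
With the dual measure $d\xi$, Plancherel's theorem on $\mathfrak g$ gives
\begin{align}
\label{eq:Plancherel}
	\int\|\phi_\xi\|_2^2\,d\xi=1,\qquad\int\langle f\phi_\xi,\phi_\xi\rangle\,d\xi=\langle f\phi,\phi\rangle+O(T^{-1/2}).
\end{align}
The derivative of $\pi(e^Z)\phi$ in the direction $W\in\mathfrak g$ is $W_Z\,\pi(e^Z)\phi$, where $W_Z=W+O(\|Z\|\,\|W\|)$.
Integrating by parts, we see that $(W-i\Tr(\xi W))\phi_\xi$ is the Fourier transform of
\[ \chi(Z)(W-W_Z)\pi(e^Z)\phi-(\partial_W\chi)(Z)\,\pi(e^Z)\phi. \]
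By \eqref{eq:Sobolev} and Plancherel's theorem,
\[ \int\bigl\|\mathcal D(W-i\Tr(\xi W))\phi_\xi\bigr\|_2^2\,d\xi\ll_{\mathcal D,W}T^{2\deg\mathcal D+1},\qquad\int\|\xi\|^2\|\phi_\xi\|_2^2\,d\xi\ll T^2. \]

Let $2\le\Xi\le\log T$ be a parameter, and fix a basis of $\mathfrak g$.
Call $\xi$ \emph{good} if $\phi_\xi\ne0$, $\|\xi\|\le\Xi T$, and
\[ \bigl\|\mathcal D(W-i\Tr(\xi W))\phi_\xi\bigr\|_2\le T^{\deg\mathcal D+3/4}\|\phi_\xi\|_2 \]
for each $W$ in the basis and each monomial $\mathcal D$ of degree at most two in the basis.
By Chebyshev's inequality, the remaining $\xi$ contribute $O(\Xi^{-2})$ to the integrals in \eqref{eq:Plancherel}.

Fix a good $\xi$ and let $\psi=\phi_\xi/\|\phi_\xi\|_2$.
For $k\le3$ and bounded $W_1,\ldots,W_k\in\mathfrak g$, induction on $k$ gives
\begin{align}
\label{eq:Symbol}
	W_1\cdots W_k\psi=\prod_{j=1}^k\bigl(i\Tr(\xi W_j)\bigr)\,\psi+O(\Xi^2T^{k-1/4})
\end{align}
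in $L^2(X)$.
Applying this to the Casimir operators, we find
\[ \tfrac12\Tr\xi^2=\lambda_1+O(\Xi^2T^{7/4}),\qquad-\tfrac i3\Tr\xi^3=\lambda_2+O(\Xi^2T^{11/4}). \]
The $\mu_j$ are the roots of $x^3+(\lambda_1-1)x-\lambda_2$, so $|\lambda_1|^{1/2}+|\lambda_2|^{1/3}\gg T$.
Thus $\xi/T$ has an eigenvalue of size $\gg1$.

Since $\xi$ is real and has trace zero, $\xi/T$ has a real eigenvalue at distance $\gg1$ from the other two.
Indeed, if the eigenvalues are $-2r$ and $r\pm is$, the distance is $\sqrt{9r^2+s^2}$.
If all three are real, we take the largest or the smallest.
This is why no condition on the position of $\mu$ is needed.

Let $\Pi$ be the spectral projection for this eigenvalue.
It is a real quadratic polynomial in $\xi/T$ with coefficients $\ll\Xi^{O(1)}$, and it has rank one.
So there is a $g\in G$ with
\[ H:=3\Pi-1=g\diag\{-1,-1,2\}g^{-1},\qquad\|g^{\pm1}\|\ll\Xi^{O(1)}. \]

Let $F$ be a smooth function on $X$ with bounded derivatives.
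The adjoint of $\Delta_j$ is central and acts on $\pi$ by $\overline{\lambda_j}$, so
\[ \langle\Delta_j(F\psi)-F\Delta_j\psi,\psi\rangle=0. \]
Expand by the product rule and apply \eqref{eq:Symbol}, using $\Tr(\xi E_{ij})=\xi_{ji}$.
The leading terms are those with one derivative on $F$.
They add up to $-i(\xi F)\psi$ for $j=1$ and to $-(\xi^2F)\psi$ for $j=2$.
Here $\xi^2$ is the square of the matrix, acting as a first-order operator, and scalar matrices act as zero.
Taking the appropriate linear combination gives
\[ \int_X(HF)\,|\psi|^2\,dm\ll\Xi^{O(1)}T^{-1/4}\|F\|_{C^3}. \]

Let $N=\sqrt{2\log T}$, and take $F(z)=f(ze^{\tau H})$ with $0\le\tau\le N$.
Then $HF=\partial_\tau F$ and $\|F\|_{C^3}\ll\Xi^{O(1)}e^{9N}T^{3/100}$.
So $\int F|\psi|^2\,dm$ varies by $O(T^{-1/5})$ over this range of $\tau$.
Set $f_g(z)=f(zg^{-1})$ and $\psi_g(z)=\psi(zg^{-1})$.
As $e^{\tau H}=ga_\tau g^{-1}$, averaging over $\tau$ gives
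\[ \int_Xf\,|\psi|^2\,dm=\int_X(A_Nf_g)\,|\psi_g|^2\,dm+O(T^{-1/5}). \]
The function $f_g$ has mean zero and $\|f_g\|_{\Lip}\ll\Xi^{O(1)}$.
By \eqref{eq:Symbol}, the Hecke cusp form $\psi_g$ has frequency at most $T^2=e^{N^2}$.
Theorem \ref{thm:Orbit} therefore bounds the right side by $O(\Xi^{O(1)}(\log\log T)^{-1/6})$.

Returning to \eqref{eq:Plancherel}, we conclude that
\[ \int_Xf\,|\phi|^2\,dm\ll\Xi^{-2}+\Xi^{O(1)}(\log\log T)^{-1/6}. \]
Theorem \ref{thm:QUE} follows by taking $\Xi$ to be a small power of $\log\log T$.

\appendix

\section{Expansion modulo $p^4$}
\label{app:BG}

We prove lemma \ref{lem:BG} by the method of \cite{BG}.
The only addition is the passage from $p$ to $p^4$, which we treat first.

Suppose $p>3$, and let $S\subset G_q$ be a symmetric set which contains $1$ and surjects onto $SL(3,\F_p)$.
We claim that $S^n=G_q$ for an absolute constant $n$.

Let $u=1+E_{12}$.
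Any lift $u(1+pZ)$ of $u$ has $p$-th power congruent to
\[ 1+pE_{12}+p\sum_{j=0}^{p-1}u^{-j}Zu^j\equiv1+pE_{12}\pmod{p^2}, \]
because the summand is a quadratic polynomial in $j$.
So no section $s:SL(3,\F_p)\to S$ is a homomorphism modulo $p^2$.
Hence some $s(g)s(h)s(gh)^{-1}\in S^3$ has the form $1+pZ$ with $Z\not\equiv0\pmod p$.

Now suppose a bounded power of $S$ contains $1+p^jZ$, with $1\le j\le3$ and $Z$ non-zero in $\mathfrak{sl}(3,\F_p)$.
Working modulo $p^{j+1}$, we can add, negate and conjugate such $Z$ at bounded cost.
Unless $Z$ is a multiple of $E_{13}$, some upper unipotent matrix $x$ has $xZx^{-1}-Z\ne0$.
At most four such steps lead to a non-zero multiple of $E_{13}$.
All non-zero multiples of $E_{13}$ are conjugate, and eight conjugates of the line $\F_pE_{13}$ span $\mathfrak{sl}(3,\F_p)$.
So a bounded power of $S$ contains every $1+p^jZ$ modulo $p^{j+1}$.
If $j<3$, a commutator of elements at the steps $1$ and $j$ starts the step $j+1$.
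This proves the claim.

We turn to the lemma.
Adding a multiple of the uniform measure, we may assume that $\nu$ has mass one.
A proper subgroup of $SL(3,\F_p)$ has index at least $p$, since the group is generated by elements of order $p$.
So each coset of a proper subgroup now has mass at most $2p^{-\delta}$.
Let $\check\nu(g)=\nu(g^{-1})$, and let $\lambda_k$ be the $2^k$-th convolution power of $\nu*\check\nu$.
These symmetric measures satisfy the same bound on cosets.

Let $\epsilon>0$ be small in terms of $\delta$, and suppose that
\[ \|\lambda_k\|_2^2>p^{1/2}|G_q|^{-1}\qquad\text{and}\qquad\|\lambda_{k+1}\|_2>p^{-\epsilon}\|\lambda_k\|_2. \]
Part 7 of theorem \ref{thm:ext} gives a set $S$ with $|S|\le p^{O(\epsilon)-1/2}|G_q|$ and $\lambda_k(gS)\ge p^{-O(\epsilon)}$ for some $g$.
By the bound on cosets, its reduction $\bar S$ generates $SL(3,\F_p)$ and has at least $p^{\delta/2}$ elements.
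Also $|\bar S^3|\le p^{O(\epsilon)}|\bar S|$, so part 6 forces $\bar S^3=SL(3,\F_p)$.
The claim, applied to $S^3$, now gives $|G_q|\le p^{O(\epsilon)}|S|$.
This is a contradiction for small $\epsilon$.

It follows that $\|\lambda_k\|_2^2\le p^{1/2}|G_q|^{-1}$ for some $k\ll1/\epsilon$.
Let $\varrho$ be a non-trivial irreducible representation of $G_q$.
The conjugates of $u$ generate $G_q$, so $\varrho(u)$ has an eigenvalue $\zeta\ne1$.
As $u$ is conjugate to $u^a$ for each $a$ prime to $p$, every such $\zeta^a$ is also an eigenvalue, and $\dim\varrho\ge p-1$.
Plancherel's formula then gives
\[ (p-1)\,\|\varrho(\nu)\|^{2^{k+2}}\le|G_q|\,\|\lambda_k\|_2^2\le p^{1/2}, \]
which proves the lemma.

\section{Large deviations for the Haar measure}
\label{app:LD}

We prove lemma \ref{lem:LD} with a martingale, controlling the visits to the cusp by a height function in the manner of Eskin, Margulis and Mozes \cite{EMM}.

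Let $C_3$ be a large absolute constant.
Choose $s\in[C_3/\beta,C_3/\beta+1]$ with $e^{3s}\in\Z$, and set
\[ n=\Bigl\lfloor\frac t{2s}\Bigr\rfloor\gg\beta t,\qquad F(z)=\frac1n\sum_{j=1}^nf(za_{2js}). \]
Then $A_tf=A_{2s}F+O(1/n)$.
If $|A_tf(z)|\ge\beta$, it follows that $|F(za_\tau)|\ge\beta/2$ for a proportion at least $\beta/4$ of $\tau\in[0,2s]$.
Since $m$ is invariant,
\begin{align}
\label{eq:Discrete}
	m\{|A_tf|\ge\beta\}\le\frac4\beta\int_X\Pr\bigl(|F(zu(v))|\ge\beta/2\bigr)\,dm(z),
\end{align}
where $v$ is uniform on $[0,1]^2$.

Fix $z$.
Let $\mathcal F_j$ be generated by the first $j$ digits, in base $e^{3s}$, of the two coordinates of $v$.
Since $a_{-s}u(v)a_s=u(e^{3s}v)$, we have
\[ zu(v)a_{js}=z_ju(v^{(j)}), \]
where $z_j$ is $\mathcal F_j$-measurable and $v^{(j)}$ is uniform on $[0,1]^2$ and independent of $\mathcal F_j$.
Call $j$ \emph{high} if $\hgt(z_j)>e^{\alpha^2s/2}$, and let $h$ be the number of high $j<2n$.

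Set $f_j=f(zu(v)a_{2js})$.
Then $f_j=\EE[f_j|\mathcal F_{2j+1}]+O(e^{-3s})$.
Unless $2j-1$ is high, part 4 of theorem \ref{thm:ext} gives $\EE[f_j|\mathcal F_{2j-1}]\ll e^{-\alpha s/2}$.
The differences $\EE[f_j|\mathcal F_{2j+1}]-\EE[f_j|\mathcal F_{2j-1}]$ are martingale differences bounded by $2$.
By Azuma's inequality,
\begin{align}
\label{eq:Azuma}
	\Pr\bigl(|F(zu(v))|\ge\beta/2\bigr)\le2e^{-c\beta^2n}+\Pr(h\ge\beta n/10).
\end{align}

For every $w\in\R^3$, both $\sup_v|wu(v)a_s|$ and $\sup_v|w(u(v)a_s)^{-T}|$ are $\gg e^s|w|$.
So part 3 of theorem \ref{thm:ext} applies at $z_j$ with $\rho\asymp\min\{1,e^s/\hgt(z_j)\}$.
We also have $\hgt(z_{j+1})\asymp\hgt(z_ju(v^{(j)})a_s)$.
With $\theta=\alpha/2$, we obtain
\[ \EE\bigl[\hgt(z_{j+1})^\theta\,\big|\,\mathcal F_j\bigr]\ll1+e^{-\theta s}\hgt(z_j)^\theta. \]
The left side is therefore at most $C_4\hgt(z_j)^\theta$ in all cases, and at most $C_4e^{-c_1s}\hgt(z_j)^\theta$ when $j$ is high.
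Here $C_4$ and $c_1>0$ are absolute and do not depend on $C_3$.
Iterating, and using $\hgt\gg1$, gives $\EE[e^{c_1sh}]\ll C_4^{2n}\hgt(z)^\theta$.
If $C_3$ is large enough, Markov's inequality yields
\[ \Pr(h\ge\beta n/10)\ll e^{-n}\hgt(z)^\theta. \]

As $\hgt^\theta$ is integrable, \eqref{eq:Discrete} and \eqref{eq:Azuma} give $m\{|A_tf|\ge\beta\}\ll\beta^{-1}e^{-c\beta^3t}$.
Since $\beta^3t\ge1/\beta$, the factor in front is absorbed by decreasing $c$.

\end{document}
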